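\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1.08in]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\CR}{cr}

\title[Long arcs and normal rational curves]{Long arcs in odd characteristic
lie on normal rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 51E21, 94B05; Secondary 11G20, 94B27}
\keywords{Arcs, normal rational curves, MDS codes, Reed--Solomon codes,
lemma of tangents, Frobenius descent}

\begin{document}
\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for every odd
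prime power $q$ and every $k\geqslant7$, each arc in $\F_q^k$ with at least
$(1-c)q+k-1$ elements lies on a normal rational curve. In coding terms, a
linear MDS code of dimension at least $7$ and minimum distance at least
$(1-c)q$ is a generalized Reed--Solomon code. This determines the order of
magnitude in Segre's extension problem for $7\leqslant k\leqslant cq/2$. In
fixed characteristic, earlier bounds allowed only $O(\sqrt q)$ missing
points.

The proof turns the tangent relations of a long planar arc into a family of
conics whose coefficients are high Frobenius powers. Such families occur in
the plane, but they cannot be compatible across the projections of a
seven-dimensional arc.
\end{abstract}
\maketitle

\section{Introduction}

In 1955 Segre \cite{Segre1955} asked how large an arc in a finite projective
space can be, whether every arc of size $q+1$ is a normal rational curve, and
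how large an arc must be to be forced into an arc of size $q+1$; see
\cite{BL2019}. This paper concerns the third question, the \emph{extension
problem}. An \emph{arc} in $\F_q^k$ is a set of at least $k$ vectors, any $k$
of which form a basis. We identify it with the corresponding subset of
$\mathrm{PG}(k-1,q)$. A \emph{normal rational curve} is a projective image of
\[
 \{(1,u,\ldots,u^{k-1}):u\in\F_q\}\cup\{(0,\ldots,0,1)\}.
\]
Arcs are the column sets of generator matrices of MDS codes. Subsets of normal
rational curves correspond to generalized Reed--Solomon codes, with $\infty$
allowed as an evaluation point.

Let $q$ be a power of an odd prime $p$, and write the size of an arc as
$q+k-1-t$. Up to lower-order terms, the arc is known to lie on a normal
rational curve when $t<\frac14\sqrt q$ \cite{Segre1967,Thas1968}, when
$t<\frac12\sqrt q$ and $p\geqslant5$ \cite{HK1996}, when
$t<\frac14\sqrt{pq}-O(p)$ and $q$ is a nonsquare \cite{Voloch1991}, and when
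$t<\sqrt q-\sqrt q/p$ and $q$ is a square \cite{BL2018}. For prime $q$, Voloch
\cite{Voloch1990} reached $t<q/45$. All these results are proved for $k=3$ and
lifted by projection. For square $q$ that route ends at $\sqrt q$, because
Kestenband \cite{Kestenband1981} found planar arcs with $t=\sqrt q+1$ that lie
on no conic. Our main theorem shows that the obstruction disappears in higher
dimension.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $q$ is an
odd prime power and $k\geqslant7$, then every arc in $\F_q^k$ of size at least
\[
 (1-c)q+k-1
\]
lies on a normal rational curve.
\end{theorem}

The hypothesis is $t\leqslant cq$. The constant does not depend on $p$ or $k$.
It is effective, but we do not compute it. The statement is false for $k=3$.
We do not decide the cases $k=4,5,6$, and we do not treat even $q$.

Recent work on Segre's first question bounds the size of an arc without
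describing the arcs near that bound. Ball \cite{Ball2012} proved the MDS
conjecture for $k\leqslant p$, and in that range he also classified the arcs of
size exactly $q+1$, apart from $k=(q+1)/2$; see \cite{Chowdhury2016}. Fan
\cite{Fan2026} proved the conjecture for odd $q$ in a range of dimensions
linear in $q$, and Chen and Huang \cite{CH2026} proved it for even $q$.

Theorem~\ref{thm:main} has two consequences, which are proved in
Section~\ref{sec:applications}. Let $m'(N,q)$ be the largest size of a complete
arc in $\mathrm{PG}(N,q)$ that is not a normal rational curve.

\begin{corollary}\label{cor:complete}
If $q$ is odd, $N\geqslant6$ and $q>4N+3$, then
\[
 \tfrac12(q+1)\leqslant m'(N,q)<(1-c)q+N.
\]
In particular, $q+1-m'(N,q)$ has exact order $q$, uniformly for
$6\leqslant N\leqslant cq/2$.
\end{corollary}

\begin{corollary}\label{cor:codes}
Let $q$ be odd. A linear $[n,k]_q$ MDS code with $\min\{k,n-k\}\geqslant7$ and
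$\max\{k,n-k\}\geqslant(1-c)q-1$ is a generalized Reed--Solomon code.
\end{corollary}

Our proof has some resemblance to that of Fan's theorem. When an arc has many more
points than tangents, its tangent relations are overdetermined enough to yield
relations among the vectors of the arc. These can be compared across
projections, and the obstruction peculiar to characteristic $p$, the kernel of
an operator $d$ with $d^p=0$, can be handled by descent. Fan takes $d$ to be an
inclusion operator and obtains a vanishing theorem, which needs
$t\leqslant k-3$. In our range the relations have nonzero solutions, and we
must describe them. Differentiation takes the place of the inclusion operator,
and no theorem of \cite{Fan2026} is used.

Two debts should be recorded. Applying the St\"ohr--Voloch theorem for
conics to Segre's envelope goes back to Voloch
\cite{Voloch1990,Voloch1991}, and nonclassical envelopes were studied in
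\cite{HK1996,GPTU2002}. Lemma~\ref{lem:derivative} adapts differential
identities that Chen and Huang \cite[Sections~3--4]{CH2026} found in
characteristic two.

Section~\ref{sec:tangent} collects the tangent identities and an interpolation
lemma. Section~\ref{sec:relation} uses adjoints of the envelope to find a
quadratic relation on a planar arc. Section~\ref{sec:descent} shows that the
coefficients of this relation are $r$th powers, for a large power $r$ of $p$.
Section~\ref{sec:cubics} compares the relations attached to the projections of
an arc in $\F_q^4$. In Section~\ref{sec:deduction} this comparison forces
certain cross-ratios to take only $r+1$ values, too few to separate the points
of the arc.

\section{Tangent forms and interpolation}\label{sec:tangent}

This section fixes notation and proves four elementary lemmas.

Throughout, $q$ is a power of an odd prime $p$, and $\F$ is an algebraic
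closure of $\F_q$. If $M$ is a vector, a matrix, or a polynomial in the
variables $v=(v_0,v_1,v_2)$, then $M^{[r]}$ is obtained by raising its entries
or coefficients to the power $r$.

Let $X$ be an arc of size $q+k-1-t$ in $\F_q^k$. For $T\subseteq X$ with
$|T|\leqslant k-3$, let $X/T$ be the image of $X\setminus T$ in
$\F_q^k/\langle T\rangle$. It is an arc with the same $t$. A planar arc has at
most $q+1$ points, so $t\geqslant1$.

We always assume that $t/q$ is sufficiently small. Constants in $O(\cdot)$ are
absolute, and $o(1)$ is a quantity bounded by a function of $t/q$ alone that
tends to zero with $t/q$. In particular $1/q=o(1)$. \emph{Almost all} means all
but a proportion $o(1)$. By Markov's inequality, a property of almost all pairs
$(x,y)$ holds, for almost all $x$, for almost all $y$.

The first lemma is standard; see \cite{KM1989,RL1989}.

\begin{lemma}\label{lem:projection}
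Let $k\geqslant4$ and $|X|\geqslant k+2$. If $X/x$ lies on a normal rational
curve for two different $x\in X$, then so does $X$.
\end{lemma}

\begin{proof}
Choose a basis in $X$ containing the two points. Invert the coordinates of the
other vectors, and take the results as the columns of a matrix $R$. Any two
rows of $R$ are independent. The normal rational curves through the coordinate
points are the coordinatewise inverses of the lines that miss all coordinate
subspaces of codimension two. Hence $X$ lies on such a curve exactly when $R$
has rank two. Projection from a basis vector deletes its row, and the two
resulting matrices share at least two rows.
\end{proof}

Until the end of Section~\ref{sec:descent}, $X$ is an arc of $n=q+2-t$ vectors
in $\F_q^3$. In the dual plane over $\F$, with coordinates $P=(P_0,P_1,P_2)$,
let $L_x$ be the line $P\cdot x=0$. No three of these lines are concurrent. We
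call $P_{xy}=L_x\cap L_y$ a \emph{vertex}.

Forms of a common degree on some of the lines $L_x$ that agree at the vertices
are restrictions of one ternary form. To see this, add the lines one at a time:
the error on a new line is divisible by the equations of the earlier ones.
Also, by B\'ezout's theorem, coprime ternary forms $U,V$ satisfy
\begin{equation}\label{eq:bezout}
 \sum_{x\in X}\deg\gcd\bigl(U|_{L_x},V|_{L_x}\bigr)\leqslant2\deg U\deg V.
\end{equation}

The next lemma is Segre's lemma of tangents, in the scaled form of
\cite{BL2018}. Put $G_x(P)=\prod_{y\ne x}P\cdot y$.

\begin{lemma}\label{lem:tangents}
There is a form $\varphi_x$ of degree $t$ on $L_x$ such that
\begin{equation}\label{eq:tangent}
 P\times P^{[q]}=\varphi_x(P)G_x(P)\,x\qquad(P\in L_x).
\end{equation}
Its roots are simple and are the $\F_q$-points of $L_x$ other than the
vertices. At $P_{xy}$ one has $\varphi_x=-\varphi_y$. There is a ternary form
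$\Phi$ over $\F_q$ of degree $2t$ with $\Phi|_{L_x}=\varphi_x^2$ for all $x$,
and $\Phi$ is not a square over $\F$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:tangent} is invariant under $\mathrm{SL}_3(\F_q)$, so take
$x=(1,0,0)$ and $y=(0,1,0)$. It then reads
$\varphi_xG_x=P_1P_2^q-P_2P_1^q$ on $L_x$ and
$\varphi_yG_y=P_2P_0^q-P_0P_2^q$ on $L_y$. This gives $\varphi_x$, its roots,
and the sign at $(0,0,1)$. The squares agree at the vertices, which gives
$\Phi$. A square root of $\Phi$ would restrict to $\pm\varphi_x$ with opposite
signs on any two lines, which is impossible for three lines.
\end{proof}

Coordinates over $\F_q$ are \emph{adapted to $x$} if, after scaling,
$x=(0,0,1)$ and every other $y\in X$ is $(1,a_y,w_y)$. In the chart
$P=(a,-1,s)$ we then have $P\cdot y=a-a_y+sw_y$. Thus $L_x$ is the line $s=0$,
and $P_{xy}$ is its point $a=a_y$. Any root of $\varphi_x$ can be placed at
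$a=\infty$. Put $\xi=a^q-a$.

\begin{lemma}\label{lem:derivative}
In coordinates adapted to $x$, let $b\in\F(a)$ have degree $o(q)$ and satisfy
$b(a_y)=w_y$ for almost all $y$. Then $\xi(b+\xi b')$ is a polynomial.
\end{lemma}

\begin{proof}
On $s=0$ put
\[
 \beta=-\xi\Bigl(\frac{\Phi_s}{2\Phi}+\sum_{y\ne x}\frac{w_y}{a-a_y}\Bigr).
\]
Then $\varphi_x\beta$ is a polynomial of degree at most $q+2t$.

Fix $y$ and let $U=\Phi\prod_{z\ne x,y}(P\cdot z)^2$. On each of $L_x$ and
$L_y$, Lemma~\ref{lem:tangents} makes $U$ a nonzero constant multiple of
$(1-\pi^{q-1})^2$, where $\pi$ is an affine parameter over $\F_q$ vanishing at
$P_{xy}$. So the gradient of $U$ vanishes at $P_{xy}$. The equation $U_s=0$
says that the bracket above is $w_y/(a-a_y)$ plus a function vanishing at
$a_y$. Hence $\beta(a_y)=w_y$ and $\beta'(a_y)=0$.

The function $b+\xi b'$ has derivative $\xi b''$. It therefore agrees doubly
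with $\beta$ at almost all $a_y$. The difference has degree at most $q+o(q)$
and has $(2-o(1))q$ zeros, so $b+\xi b'=\beta$. Finally, $\varphi_x$ divides
$\xi$.
\end{proof}

The last lemma is a low-degree test in the manner of \cite{PS1994}.

\begin{lemma}\label{lem:glue}
Let $D$ be an integer with $1\leqslant D=o(q)$. For almost all $x$, let $e_x$
be a rational function on $L_x$ of degree at most $D$. Suppose that, for almost
all pairs, $e_x$ and $e_y$ take the same finite value at $P_{xy}$. Then some
rational function of degree $O(D)$ on the plane restricts to $e_x$ for almost
all $x$.
\end{lemma}

\begin{proof}
Call the other pairs faulty. Given $Y\subseteq X$ of size $140D$, call $x$
regular if it forms a faulty pair with at most $10D$ members of $Y$. A random
choice gives $Y$ such that almost all elements of $X$, and all but $10D$
elements of $Y$, are regular.

Seek forms $U,V$ of degree $100D$ with $U=e_xV$ at $P_{xy}$ for every
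nonfaulty pair in $Y$. There are more than $10^4D^2$ unknowns and fewer than
$9800D^2$ equations, so a nonzero solution exists. On $L_x$, the numerator of
$U-e_xV$ has degree at most $101D$. It therefore vanishes identically for
regular $x\in Y$. For any other regular $x$ it now has at least $120D$ zeros,
and again vanishes. It follows that $V\ne0$, and $U/V$ is the required
function.
\end{proof}

\section{A quadratic relation on planar arcs}\label{sec:relation}

In this section and the next, $X$ does not lie on a conic. Then no conic
contains almost all of $X$. Indeed, such a conic would be nonsingular and
defined over $\F_q$. A point of $X$ off it lies on at least $(q-1)/2$ of its
secants, and each of these contains a point of the conic outside $X$.

Let $\Phi_0$ be the product of the irreducible factors of $\Phi$ over $\F$ that
have odd multiplicity. Let $\C$ be the curve $\Phi_0=0$ and $d$ its degree, so
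$0<d\leqslant2t$. The aim of the section is the following statement.

\begin{proposition}\label{prop:relation}
There is a form $Q(P,v)$ of bidegree $(O(d),2)$, not divisible by $P\cdot v$,
that vanishes on $L_x\times\{x\}$ for almost all $x$.
\end{proposition}

We construct $Q$ from forms of degree less than $d$ that have almost $d$ zeros
on $L_x$. If $\C$ has large genus, these forms come from its osculating conics.
Otherwise they come from its tangent lines.

\subsection{Marked points}

The restriction of $\Phi_0$ to $L_x$ is a square dividing $\varphi_x^2$. Thus
$L_x$ meets $\C$ in $d/2$ points, each with multiplicity two. We call them
\emph{marked}. They are $\F_q$-points, they are not vertices, and
$\Phi/\Phi_0$ does not vanish at them. A marked point is either a double point
of $\C$, or a smooth point with tangent $L_x$ that is not a flex.

Let $\C_i$ be the components of $\C$, with degrees $d_i$ and geometric genera
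$g_i$, and put $g=\sum g_i$. At most $d_id$ singular points of $\C$ lie on
$\C_i$. Hence any family of almost all the lines $L_x$ carries
\begin{equation}\label{eq:marked}
 (\tfrac12-o(1))qd_i
\end{equation}
smooth marked points of $\C_i$. In particular, $\C_i$ is defined over $\F_q$
and is not a line. It is not a conic either, since the dual conic would contain
almost all of $X$. So $d_i\geqslant3$, and the Hasse--Weil bound gives
$g_i\geqslant(\frac1{12}-o(1))d_i\sqrt q$. Thus $d_i=o(g_i)$.

We use the following facts. Consider a base-point-free linear series of degree
$e$ and dimension $N$ on a smooth geometrically irreducible curve of genus
$\gamma$, all defined over $\F_q$. Let $j_0<\cdots<j_N$ be its vanishing orders
at a point, and let $\epsilon_0<\cdots<\epsilon_N$ be the generic orders, so
that $\epsilon_l\leqslant j_l$.
\begin{enumerate}[label=(\alph*)]
\item At most $(2\gamma-2)\sum\epsilon_l+(N+1)e$ points have nongeneric orders
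\cite[Theorem~1.5]{SV1986}.
\item If $\epsilon$ is a generic order and $p\nmid\binom\epsilon\mu$, then
$\mu$ is a generic order \cite[Corollary~1.9]{SV1986}.
\item Omitting a suitable generic order leaves $\nu_0<\cdots<\nu_{N-1}$ such
that $\nu_{N-1}\leqslant j_N-j_1$ at every rational point, and the number of
rational points is at most $\bigl((2\gamma-2)\sum\nu_l+(q+N)e\bigr)/N$
\cite[Proposition~2.1, Corollary~2.6, Theorem~2.13]{SV1986}.
\item If $\epsilon_N=r$ is a power of $p$, then the coordinate functions of the
series are linearly dependent over the field of $r$th powers
\cite[Theorem~1]{GV1987}.
\end{enumerate}

\begin{lemma}\label{lem:osculating}
For each $i$ there is a divisor $r$ of $q$ with $q/r=O(d)$, and there is a
generically nonsingular quadratic form $Z^*(v)$ with the following properties.
Its coefficients are sections of a line bundle of degree $o(g_i)$ on the
normalization of $\C_i$. For every $x$, the section $Z^*(x^{[1/r]})$ vanishes
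doubly at each smooth marked point of $\C_i$ on $L_x$.
\end{lemma}

\begin{proof}
Take the series cut out by conics, with $N=5$ and $e=2d_i$. At a smooth marked
point its orders begin $0,1,2,3,4$. So the generic orders are $0,1,2,3,4,r$ for
some $r\leqslant2d_i$. By (c) and \eqref{eq:marked},
\[
 d_i^2\sum\nu_l\geqslant(2g_i-2)\sum\nu_l\geqslant(\tfrac12-o(1))qd_i.
\]
Hence $\nu_4=r$ and $q/r=O(d)$, so $1/r=o(1)$. If $r$ were not a power of $p$,
then (b) would make it a sum of two smaller orders, giving $r\leqslant8$.

By (d), there is a nonzero quadratic form $Z$ over the function field such that
$Z^{[r]}$ vanishes at the generic point of $\C_i$. Hasse derivatives of order
less than $r$ commute with multiplication by $r$th powers. So the coefficients
of $Z^{[r]}$ are proportional to the maximal minors of the matrix of
derivatives of orders $0,\ldots,4$ of the six quadratic monomials. These minors
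are sections of a bundle of degree $10(2g_i-2)+10d_i$. We may therefore take
the coefficients of $Z$ to be sections without common zero of a bundle of
degree $O(g_i/r)=o(g_i)$. Put $Z^*=\adj Z$.

Parametrize the curve by $P(\pi)$ near a smooth marked point $P(0)\in L_x$.
Write $Z^{[r]}\equiv Z_0+\pi^rZ_1$ modulo $\pi^{2r}$, with $Z_0\ne0$. Then
\[
 Z_0(P(\pi))+\pi^rZ_1(P(\pi))\equiv0\pmod{\pi^{2r}}.
\]
The first term has order at least $r>4$. Its order is therefore $j_5$, and
$j_5\geqslant r+1$ by (c). Hence $Z_1(P(0))=0$. A pair of lines has order at
most four, so $Z_0$ is nonsingular, and it is tangent to $L_x$ at $P(0)$.

Restrict $Z^{[r]}$ to $L_x$, using a basis that begins with $P(0)$. The first
diagonal entry is divisible by $\pi^{2r}$, and the off-diagonal entry by
$\pi^r$. So $\pi^{2r}$ divides the determinant, which is a nonzero constant
multiple of $Z^*(x^{[1/r]})^r$.
\end{proof}

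\begin{lemma}\label{lem:double}
With at most $(6+o(1))g$ exceptions, a singular marked point has two smooth
branches with a common tangent.
\end{lemma}

\begin{proof}
Fix a chart $P=(a,-1,s)$ over $\F_q$. Put $G=\prod_xP\cdot x$ and
\[
 E=(a^q-a)\Phi_a+(s^q-s)\Phi_s,\qquad
 I=\Phi_{aa}\Phi_s^2-2\Phi_{as}\Phi_a\Phi_s+\Phi_{ss}\Phi_a^2.
\]
We claim that $2E^2=G^2I$ on $\C$.

These polynomials are invariant under affine changes over $\F_q$ of determinant
one. Move an affine smooth marked point to the origin, and its line $L_x$ to
$s=0$. Let $\lambda=\Phi_s(0,0)$ and $\mu=\varphi_x'(0)^2$. Equation
\eqref{eq:tangent} gives $\varphi_xG_s=a^q-a$ on $s=0$, so
$G_s(0,0)^2=1/\mu$. The leading terms along $\C$ are
\[
 s\sim-\mu a^2/\lambda,\qquad E\sim-\mu a^2,\qquad
 G^2\sim\mu a^4/\lambda^2,\qquad I\sim2\mu\lambda^2.
\]
Thus $2E^2-G^2I$ vanishes there to order at least five. It has degree at most
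$2q+O(t)$, and by \eqref{eq:marked} it has at least $(\frac52-o(1))qd_i$ zeros
on $\C_i$. The claim follows from B\'ezout's theorem.

On a branch $s=s(a)$ one has $I=-\Phi_s^3s''$. At an affine marked node,
$\Phi_s$ has order one on the branch, whereas the claim makes the order of $I$
even. So the branch has a flex. By (a), applied to lines, at most $6g+3d$
branches are singular or have a flex. At most $d$ marked points lie at
infinity. Every remaining double point is of the stated kind.
\end{proof}

\subsection{Adjoint forms}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
Let $M$ be the number of singular marked points, and put
$j=2\lceil M/\sqrt{nd}\rceil$. Then $jd=o(M+g)$, and almost every $L_x$
contains at most $j/2$ singular marked points. For such $x$ we have the
following principle.
\begin{quote}
$(*)$ A form of degree $d-3-j$ that vanishes doubly along $\C$ at every smooth
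marked point of $L_x$ vanishes on $L_x$.
\end{quote}
Indeed, $L_x$ is tangent to $\C$ at these points, so the form has at least
$d-j$ zeros on $L_x$.

Let $K$ and $H$ be the canonical and hyperplane classes on the normalization of
$\C$. Its regular differentials are sections of the dualizing sheaf
$\mathcal O_\C(d-3)$, and the two sheaves agree at smooth points. Hence every
section of $K-jH$ is the restriction of a form of degree $d-3-j$.

\smallskip\noindent\emph{Case 1: $M>11g$.}
Write the tangent line of $\C$ as $(\gamma_0:\gamma_1:\gamma_2)$, where the
$\gamma_l$ are sections without common zero of a class $J$ on the
normalization. Then $\deg J\leqslant2g+2d$. Let $M_2$ be the number of marked
points with two smooth tangent branches, and let $B$ be the sum of their $2M_2$
branches. By Riemann--Roch, the sections $\zeta$ of $K-jH-2J+B$ form a space of
dimension at least $2M_2-jd-2\deg J$.

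Consider one of these points, where the branches have contact order
$e\geqslant2$. The completed local ring of $\C$ consists of the pairs of power
series in a common parameter $\pi$ that agree modulo $\pi^e$. Trivialize $J$ by
a coordinate $\gamma_l$ that is nonzero at the point. Relative to a generator
of the dualizing sheaf, $\zeta$ is a pair of series divisible by $\pi^{e-1}$.
Require their coefficients of $\pi^{e-1}$ to agree. Since the tangents
coincide, this one linear condition puts every product
$\zeta\gamma_l\gamma_{l'}$ in the local ring.

By Lemma~\ref{lem:double}, $M_2>jd+2\deg J$. So some $\zeta\ne0$ satisfies all
$M_2$ conditions. Lift the three coefficients of
$\zeta(\gamma_0v_2-\gamma_2v_0)^2$ to forms of degree $d-3-j$, obtaining $Q$.
It is nonzero and does not involve $v_1$, so $P\cdot v$ does not divide it. At
a smooth marked point of $L_x$ the tangent line is $x$. Thus $(*)$ applies to
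$Q(P,x)$.

\smallskip\noindent\emph{Case 2: $M\leqslant11g$.}
Choose $i$ with $g_i/d_i\geqslant g/d$, so that $jd_i=o(g_i)$. Take $r$ and
$Z^*$ from Lemma~\ref{lem:osculating}. By Riemann--Roch, we can multiply $Z^*$
by a nonzero section so that its coefficients become sections of $K-jH$. Extend
them by zero to the other components, and lift them to forms. We obtain a
generically nonsingular quadratic form $R(P,v)$ of degree less than $d$ in $P$.
By $(*)$, $R(P,x^{[1/r]})=0$ on $L_x$ for almost all $x$.

For $P\in L_x$, the point $x^{[1/r]}=x^{[q/r]}$ lies on the line
$P^{[q/r]}\cdot v=0$. Restrict $R$ to this line, with coordinate $z=v_1/v_0$.
This gives a nonzero polynomial of degree $O(d)$ in $P$ and at most two in $z$.
For almost all $x$ it vanishes on $L_x$ at $z=z_x:=(x_1/x_0)^{1/r}$. No value
$z_x$ occurs more than twice.

A factor $U(P)z+V(P)$ cannot account for $n/3$ of these $x$. Otherwise $U$ and
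$V$ would vanish at the corresponding vertices with $z_x\ne z_y$, hence on the
corresponding lines, hence identically. So there is an irreducible polynomial
$z^2-e_1z+e_2$ over $\F(a,s)$, with coefficients of degree $O(d)$, such that
\begin{equation}\label{eq:firstintegral}
 z_x^2-e_1z_x+e_2=0\quad\text{on $L_x$, for almost all $x$.}
\end{equation}

The functions $e_1,e_2$ are not both constant. While both are $p$th powers,
replace $e_1,e_2$ and the $z_x$ by their $p$th roots. This preserves
irreducibility and \eqref{eq:firstintegral}. Eventually the conjugate roots
$z,\bar z$ have nonzero differentials. The symmetric differential
\[
 \omega=(\mathrm de_2)^2-e_1\,\mathrm de_1\,\mathrm de_2+e_2(\mathrm de_1)^2
 =-(z-\bar z)^2\,\mathrm dz\,\mathrm d\bar z
\]
is then nonzero. Along $L_x$ we have $\mathrm de_2=z_x\,\mathrm de_1$, so
$\omega$ restricts to zero by \eqref{eq:firstintegral}. The line $P\cdot v=0$
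has direction $(\mathrm da,\mathrm ds)=(v_2,-v_0)$. Substituting this in
$\omega$ and clearing denominators gives $Q$, which again does not involve
$v_1$.
\end{proof}

Later sections use Proposition~\ref{prop:relation} and the count
\eqref{eq:marked}.

\section{Frobenius descent}\label{sec:descent}

We now determine the shape of the quadratic relation. Given a divisor $r$ of
$q$, put $\vartheta=a^{q/r}$. On $\F_q$ this is the $r$th root of $a$. Call an
element of $\F(a)$ \emph{small} if its degree is $o(q/r)$. Boundedly many field
operations and differentiations preserve smallness.

\begin{theorem}\label{thm:planar}
There are a divisor $r$ of $q$ and a form $Q(P,v)$ of bidegree $(m,2)$ such that
\[
 1/r=o(1),\qquad 1\leqslant m=(1+o(1))q/r^2,\qquad mr=O(d),\qquad\det Q\ne0,
\]
and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The form $Q^{[r]}$ vanishes on $L_x\times\{x\}$ for almost all $x$. Every
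form of bidegree $(O(t),O(1))$ with this property vanishes on
\[
 \Sigma=\{(P,v):P\cdot v=Q^{[r]}(P,v)=0\}.
\]
\end{enumerate}
For almost all $x$, in any coordinates adapted to $x$:
\begin{enumerate}[label=\textup{(\roman*)},start=2]
\item At $P=(a,-1,0)$, the conic $Q^{[r]}=0$ is parametrized by
$u\mapsto(1,u,h(u)/f(u))$. Here $f,h\in\F(a)[u]$ are coprime, $\deg f=1$,
$\deg h\leqslant2$, and their coefficients are $r$th powers of functions of
degree $O(m)$. The function $b=h(a)/f(a)$ satisfies $b(a_y)=w_y$ for almost all
$y$. Both $b$ and the root $\rho=\sigma^r$ of $f$ have degree $(1+o(1))q/r$.
\item Each coefficient of $f$ and $h$ equals $\alpha+\beta\vartheta$ with
$\alpha,\beta$ small. Moreover, $f(a)=\kappa(\vartheta-\sigma)$ with $\kappa$
small.
\item With $O(m)$ exceptions, the marked points of $L_x$ are zeros of $a-\rho$,
and the zeros of $a-\rho$ are poles of $b$.
\end{enumerate}
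\end{theorem}

Part (iii) is useful because $\vartheta$ behaves like an indeterminate over the
small functions.

\begin{lemma}\label{lem:degree}
A nonzero polynomial in $z$ of bounded degree with small coefficients does not
vanish at $z=\vartheta$. If a quotient $\Psi(z)$ of two such polynomials has
degree $i$ in $z$, then $\Psi(\vartheta)$ has degree $(i+o(1))q/r$ in $a$.
\end{lemma}

\begin{proof}
After denominators are cleared, the top term in $z$ dominates the degree in
$a$. Euclid's algorithm puts $\Psi$ in lowest terms with small coefficients.
Any common factor created by the substitution divides the resultant in $z$,
which is small.
\end{proof}

\subsection{Extracting roots}

For a power $r$ of $p$, let $\Lambda_r=\F[P,v]/(\sum_lP_lv_l^r)$. The element
$v_0$ is prime, and inverting it gives a localization of a polynomial ring. By
Nagata's criterion, $\Lambda_r$ has unique factorization.

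A \emph{relation of level $r$} on $X'\subseteq X$ is a form $Q$ of bidegree
$(m,2)$, irreducible in $\Lambda_r$, such that $Q^{[r]}$ vanishes on
$L_x\times\{x\}$ for all $x\in X'$. Its surface $\Sigma$ is irreducible, being
the image of the surface defined by $Q$ in $\Lambda_r$ under
$v\mapsto v^{[r]}$.

\begin{lemma}\label{lem:resultant}
If a form $U$ of bidegree $(D,e)$ vanishes on $L_x\times\{x\}$ for more than
$2D+e(mr+2)$ elements $x\in X'$, then it vanishes on $\Sigma$. If also
$U=V^{[r]}$, where $V$ has degree less than $m$ in $P$, then $V=0$ in
$\Lambda_r$.
\end{lemma}

\begin{proof}
The resultant in $v$ of $P\cdot v$, $Q^{[r]}$ and $U$ has degree $2D+e(mr+2)$
and vanishes on the given lines. So it is zero. Thus $U$ vanishes on a
two-dimensional subset of $\Sigma$, and hence on $\Sigma$. In the second case
$Q$ divides $V$ in $\Lambda_r$, and the degree in $P$ forces $V=0$.
\end{proof}

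Below, $\nabla$ is the gradient in $P$.

\begin{lemma}\label{lem:descent}
On a set $X'$ containing almost all of $X$ there is a relation $Q$ of some
level $r$ with $\nabla Q\ne0$, $mr=O(d)$ and $q=O(mr^2)$.
\end{lemma}

\begin{proof}
Factor the form of Proposition~\ref{prop:relation} in $\Lambda_1$. Factors
independent of $v$ account for $O(d)$ lines. Suppose a factor $U(P)\cdot v$
accounts for $n/3$ lines. Then $U\times P$ vanishes at their vertices, hence
identically, and the factor is zero in $\Lambda_1$. This is impossible, so we
obtain a relation of level one on almost all of $X$. Its degree satisfies
$m=O(d)$, and $m\geqslant1$ because no conic contains almost all of $X$.

For a relation of level $r$, the vector $V=v^{[r]}\times\nabla Q$ vanishes on
$L_x\times\{x^{[1/r]}\}$ for every $x\in X'$. Its entries have bidegree
$(m-1,r+2)$. If $V\ne0$ in $\Lambda_r$, then Lemma~\ref{lem:resultant} gives
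$|X'|=O(mr^2)$, and we are done. Suppose that $V=0$ in $\Lambda_r$. We show
that $Q$ may be chosen with $\nabla Q=0$.

If $r>1$, write $V=(\sum_lP_lv_l^r)R$, where the vector $R$ is quadratic in
$v$. Since $r\geqslant3$, we may compare the coefficients of each $v_l^r$. This
gives $\mathbf e_l\times\nabla Q=P_lR$, where $\mathbf e_l$ is a unit vector.
The $l$th entry gives $R_l=0$. Hence $\nabla Q=0$.

If $r=1$, put $\pi=P\cdot v$. By unique factorization, a vector $U$ with
$v\times U\equiv0$ modulo $\pi$ is a multiple of $v$ modulo $\pi$. So
$\nabla Q\equiv\ell v$. After subtracting $\pi\ell$ from $Q$ we have
$\nabla Q=\pi U$, with $U$ linear in $v$. Taking the curl gives
$v\times U\equiv0$, so $U\equiv\mu(P)v$. After subtracting $\mu\pi^2/2$ we have
$\nabla Q=\pi^2R(P)$. The curl now gives $v\times R\equiv0$, so $R=0$.

In both cases $Q=Q_1^{[p]}$ for a form $Q_1$ of bidegree $(m/p,2)$. The map
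$U\mapsto U^{[p]}$ induces a homomorphism $\Lambda_{rp}\to\Lambda_r$, so $Q_1$
is irreducible. It is a relation of level $rp$ on the same set $X'$. This step
preserves $mr$ and decreases $m$, so the process ends.
\end{proof}

Fix this relation. Since $d\leqslant2t$, we have $1/r=o(1)$, $r=o(q)$ and
$m=o(q/r)$, and also $m=o(d)$. In particular, $\vartheta'=0$ and functions of
degree $O(m)$ are small. Part (i) of Theorem~\ref{thm:planar} follows from
Lemma~\ref{lem:resultant}.

\begin{lemma}\label{lem:discriminant}
Regard $Q$ as a symmetric matrix, and put
$\widetilde\Phi=P^{\mathsf T}(\adj Q)^{[r]}P$. Then $\Phi_0$ divides
$\widetilde\Phi$, and $\det Q\ne0$.
\end{lemma}

\begin{proof}
Irreducibility gives $\adj Q\ne0$. The quadratic monomials in $P$ are
independent over the $r$th powers, so $\widetilde\Phi\ne0$.

For $x\in X'$, define $\widetilde\varphi_x$ on $L_x$ by
$P\times Q^{[r]}x=\widetilde\varphi_x\,x$. With $x=(1,0,0)$ and $y=(0,1,0)$,
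\[
 \widetilde\varphi_x=P_1Q_{02}^r-P_2Q_{01}^r,\qquad
 \widetilde\varphi_y=P_2Q_{01}^r-P_0Q_{12}^r.
\]
Thus $\widetilde\varphi_x^{\,2}=-\widetilde\Phi$ on $L_x$, and
$\widetilde\varphi_x=-\widetilde\varphi_y$ at $P_{xy}$. By
Lemma~\ref{lem:tangents}, the products $\varphi_x\widetilde\varphi_x$ are
restrictions of one form $R$. Then $R^2+\Phi\widetilde\Phi$ has degree $o(q)$
and vanishes on almost all the lines, so it is zero.

Hence each factor of $\Phi_0$ has odd multiplicity in $\widetilde\Phi$. If
$\det Q=0$, then $\adj Q=\delta UU^{\mathsf T}$ for a polynomial vector $U$ and
a form $\delta$ of degree at most $2m$. So
$\widetilde\Phi=\delta^r(U^{[r]}\cdot P)^2$, and $\Phi_0$ divides $\delta$.
This contradicts $m=o(d)$.
\end{proof}

\subsection{Restriction to a line}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Take $x\in X'$ such that $\det Q$ does not vanish identically on $L_x$. Pass to
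adapted coordinates, changing the variables $v$ of $Q$ by the $r$th root of the
coordinate matrix. Then
\[
 Q\bigl((a,-1,0),(1,u,w)\bigr)=N(u)-w\Delta\,(E_0+E_1u),
 \qquad N(u)=N_0+N_1u+N_2u^2.
\]
Here $N_l,\Delta,E_l\in\F[a]$ have degree at most $m$, and $E_0,E_1$ are
coprime. Put
\[
 f(u)=E_0^r+E_1^ru,\qquad h(u)=\sum_l(N_l/\Delta)^ru^l,\qquad\sigma=-E_0/E_1.
\]
The polynomials $f,h$ are coprime because the conic is nonsingular. The
equation $Q^{[r]}(P_{xy},y)=0$ gives $b(a_y)=w_y$ for almost all $y$. Also
$\deg b\leqslant mr+2$. By Lemma~\ref{lem:derivative}, $\xi(b+\xi b')$ is a
polynomial.

\smallskip\noindent\emph{Step 1: the poles of $b$.}
Up to a constant, $\widetilde\varphi_x=\Delta^rf(a)$. By
Lemma~\ref{lem:discriminant}, all but $m+1$ marked points of $L_x$ are roots of
$f(a)$. In particular $E_1\ne0$. Since the derivative of $f(a)$ is $E_1^r$, its
roots are simple. They are the zeros of $a-\rho$.

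At a root where $\det Q\ne0$, the function $b$ has a simple pole. This proves
(iv). Such a root lies in $\F_q$, since otherwise $\xi(b+\xi b')$ would have a
double pole. On $\F_q$ we have $f(a)=(E_0+E_1\vartheta)^r$. Therefore
\begin{equation}\label{eq:commonroots}
 \text{all but $3m$ roots of $f(a)$ are poles of $b$ and roots of }
 E_0+E_1\vartheta.
\end{equation}
It follows that $\deg f(a)\leqslant q/r+4m$.

\smallskip\noindent\emph{Step 2: the common factor.}
Put $\delta_x=m-\max\{\deg E_0,\deg E_1\}$. This is the degree of the common
factor of the two coefficients of $w$, viewed as binary forms of degree $m$. It
does not depend on the adapted coordinates. We claim that $\delta_x=o(m)$ for
almost all $x$. For this step, place at $a=\infty$ a marked point where
$\det Q\ne0$, so that $\delta_x=\deg\Delta$.

Substitute $a=a^q-\xi$ for the variable $u$. This gives
\[
 \Delta^rh(a)=n_0-n_1\xi+n_2\xi^2,\qquad f(a)=e_0-e_1\xi,
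\]
with coefficients in $\F[a^r]$. Here $n_0=N(\vartheta)^r$, and $e_0,e_1$ are
coprime. A direct calculation gives
\[
 \xi(b+\xi b')=
 \frac{n_0e_0\xi-2n_0e_1\xi^2+(n_1e_1-n_2e_0)\xi^3}{\Delta^rf(a)^2}.
\]
Now $1,\xi,\ldots,\xi^{r-1}$ is a basis of $\F[a]$ over $\F[a^r]$. So
$\Delta^r$ divides $n_0e_0$ and $n_0e_1$, and hence $\Delta$ divides
$N(\vartheta)$. Consequently $\Delta$ divides the restrictions to $L_x$ of
$\det Q$ and of all the forms
\[
 U_{\mathbf e}(P)=Q\bigl(P,P^{[q/r]}\times\mathbf e\bigr),\qquad
 \mathbf e\in\F^3.
\]

Suppose all $U_{\mathbf e}$ vanish on some irreducible curve. On its
normalization, $Q$ is then the product of $P^{[q/r]}\cdot v$ and a linear form
whose coefficients are regular sections of $\mathcal O(m-q/r)$. These sections
are zero because $m<q/r$. So $Q$ vanishes on the curve, contrary to
irreducibility. Thus a general $U_{\mathbf e}$ is coprime to $\det Q$, and
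\eqref{eq:bezout} gives $\sum_x\delta_x=O(mq/r)=o(mn)$. This proves the claim.

For almost all $x$, therefore, $\rho$, $f(a)$ and $b$ have degree
$(1+o(1))mr$. Step~1 now gives $mr\leqslant(1+o(1))q/r$.

\smallskip\noindent\emph{Step 3: dependence on $\vartheta$.}
For $y\in X'$, the vector $\nabla Q(P,y^{[1/r]})$ is a multiple of $y$ along
$L_y$. Apply Lemma~\ref{lem:resultant} to a nonzero entry of $\nabla Q$. It
shows that this multiple is identically zero for only $O(mr)$ elements $y$. For
any other $y$ it has fewer than $m$ zeros. So it is nonzero at $P_{xy}$ for
almost all pairs.

For almost all $x$ and $y$, then, $w_y$ is a ratio of two entries of
$\nabla Q(P_{xy},y^{[1/r]})$. Moreover, $y^{[1/r]}$ is the value at $a=a_y$ of
\[
 \Bigl(1,\ \vartheta,\ \frac{N(\vartheta)}{\Delta(E_0+E_1\vartheta)}\Bigr).
\]
So $b$ agrees at almost all $a_y$ with $\Psi(\vartheta)$, where $\Psi(z)$ has
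small coefficients and degree at most four. Both functions have degree $o(q)$,
so $b=\Psi(\vartheta)$.

Since $q/r=O(mr)$, the function $b$ is not small. By Step~2 and
Lemma~\ref{lem:degree}, $\Psi$ has degree one and $mr=(1+o(1))q/r$. This
completes (ii).

By \eqref{eq:commonroots}, the ratio $f(a)/(E_0+E_1\vartheta)$ is now small, so
$f(a)=\kappa(\vartheta-\sigma)$. The denominator of $\Psi$ is proportional to
$E_0+E_1z$. Otherwise their resultant would be a nonzero small polynomial
vanishing at all the roots in \eqref{eq:commonroots}. Hence both $f(a)$ and
$h(a)=f(a)b$ have the form $\alpha+\beta\vartheta$ with $\alpha,\beta$ small.
So do their derivatives. The coefficients of $f$ and $h$ are constants for
differentiation, so Taylor's formula at $u=a$ gives (iii).
\end{proof}

\section{Twisted cubics and compatible projections}\label{sec:cubics}

We now compare the planar projections of one arc. For each planar projection
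that lies on no conic, fix $r$ and $Q$ as in Theorem~\ref{thm:planar}.

Let $X$ be an arc in $\F_q^k$, and let $S\subseteq X$ have size $k-2$.
Coordinates are \emph{adapted to $S$} if the elements of $S$ are the last $k-2$
unit vectors and every other $z\in X$ is $(1,a_z,\ldots)$. For $x\in S$, the
first two coordinates and the coordinate of $x$ are adapted to $x$ in the
planar arc $X/(S\setminus\{x\})$. Whenever Theorem~\ref{thm:planar} applies to
this point, denote its data by $f_x,h_x,b_x,\rho_x,\sigma_x$. For all $x\in S$
these involve the same variable $a$.

\begin{theorem}\label{thm:space}
Let $X$ be an arc in $\F_q^4$ that lies on no twisted cubic. Then almost all
projections $X/x$ have the same $r$. For almost all $x$, there is a vector
$A(P)$ of forms of degree at most $(1+o(1))q/r^2$ on the dual plane of $X/x$
with the following property. For almost all $y$, in coordinates adapted to
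$\{x,y\}$, one has $\rho_x\ne\rho_y$ and
\begin{equation}\label{eq:A}
 A^{[r]}|_{L_y}=\Bigl(1:\rho_x:\frac{h_y(\rho_x)}{f_y(\rho_x)}\Bigr).
\end{equation}
\end{theorem}

The essential assertion is the degree bound, which forces cancellation in the
last coordinate of \eqref{eq:A}.

\begin{proof}
By Lemma~\ref{lem:projection}, at most one $X/x$ lies on a conic. So the data
of both $x$ and $y$ exist for almost all pairs. Fix $x$ for which they exist
for almost all $y$. Write $\F^4=\F^3\oplus\F x$, and let $\theta$ be the last
coordinate. We work in the dual plane of $X/x$, to which $Q,\Sigma,\C,d$ refer.

\smallskip\noindent\emph{Step 1: interpolating the chords.}
At $P=P_{yz}$, the span of $y$ and $z$ is the graph of a linear form $\ell_P$
on $\{v:P\cdot v=0\}$. Choose general coordinates over $\F$, use the chart
$P_1=-1$, and write $\ell_P=\lambda v_0+\mu v_2$.

At the point of $L_y$ with adapted parameter $a$, define $\ell_P$ by the span
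of $y$ and $(1,a,b_y(a),b_x(a))$. This agrees with the first definition at
almost all vertices, and it does not depend on $b_y$. The numbers $\lambda,\mu$
are the values of $\ell_P$ at $(1,P_0,0)$ and $(0,P_2,1)$, and these vectors
are linear in $P$. Hence, along $L_y$,
\begin{equation}\label{eq:chord}
 \lambda=(c_1b_x+l_1)/l_0,\qquad\mu=(c_2b_x+l_2)/l_0,
\end{equation}
where the $l_i\in\F[a]$ have degree at most one and the $c_i$ are constants.
This holds in any coordinates, and $c_1c_2\ne0$ in general ones.

By Lemma~\ref{lem:glue}, $\lambda$ and $\mu$ extend to rational functions on
the plane that satisfy \eqref{eq:chord} for almost all $y$. Write
$(1:\lambda:\mu)=(\tau:U:V)$, using forms of degree $D=O(t)$ with no common
factor. Apply \eqref{eq:bezout} to two general combinations of them. It shows
that the restriction of this map to almost every $L_y$ has degree $(1-o(1))D$.
That degree is also $\deg b_x+O(1)=(1+o(1))q/r$, where $r$ belongs to $X/y$.

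Distinct powers of $p$ differ by a factor of at least three. So almost all
$X/y$ have the same $r$, and $D=(1+o(1))q/r$. We may assume that $X/x$ also has
this $r$. Let $m=(1+o(1))q/r^2$ be the degree of its form $Q$.

\smallskip\noindent\emph{Step 2: $\rho_x\ne\rho_y$.}
We first show that $\tau$ vanishes on no component $\C_i$. For almost all $y$,
\[
 Uy_0+Vy_2=\theta(y)\tau\quad\text{on }L_y.
\]
Let $u=\gamma_2/\gamma_0$, where $\gamma$ is the tangent line of $\C_i$. If
$\tau=0$ on $\C_i$, the right side vanishes doubly at each smooth marked point
of $\C_i$ on $L_y$. At these points we get $U+uV=0$ and
$\mathrm dU+u\,\mathrm dV=0$, with differentials taken along $\C_i$. Both are
equations of degree $O(t)$, so by \eqref{eq:marked} they hold on all of $\C_i$.
Then $V\,\mathrm du=0$. A general point of $\C_i$ is not a flex, so
$\mathrm du\ne0$. Thus $\tau,U,V$ all vanish on $\C_i$, a contradiction.

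Hence $\tau$ vanishes at no more than $Dd$ marked points. By \eqref{eq:chord},
for almost all $y$ only $o(d)$ marked points of $L_y$ are poles of $b_x$. If
$\rho_x=\rho_y$, then Theorem~\ref{thm:planar}(iv), applied to both planes,
makes $d/2-O(m)$ of them poles of $b_x$. This is impossible, since $m=o(d)$.

\smallskip\noindent\emph{Step 3: one twisted cubic at each vertex.}
In coordinates adapted to $\{x,y\}$, substitute $a=a_z$ in the coefficients of
\[
 u\longmapsto\Bigl(1,u,\frac{h_y(u)}{f_y(u)},\frac{h_x(u)}{f_x(u)}\Bigr).
\]
For almost all $(y,z)$, the two fractions then have simple poles, distinct from
each other and from $a_z$. We obtain a twisted cubic $\Gamma_{yz}$ through
$x,y,z$. Its projection from $x$ is the nonsingular conic
$Q^{[r]}(P_{yz},v)=0$. We claim that $\Gamma_{yz}=\Gamma_{zy}$ for almost all
pairs.

Take any coordinates on $\F^3$, and put $u=v_2/v_0$. In the chart $P_1=-1$, the
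line $P\cdot v=0$ has direction $(-u,1)$. Let $\partial^{(j)}$ be the $j$th
Hasse derivative in that direction. Then
\begin{equation}\label{eq:jets}
 \partial^{(j)}\lambda+u\,\partial^{(j)}\mu=0\quad(1\leqslant j\leqslant8),
 \qquad
 \partial^{(2)}\mu\cdot\partial^{(4)}\mu=(\partial^{(3)}\mu)^2
\end{equation}
on $L_y\times\{y\}$ for almost all $y$. The first equations hold because
$\ell_P(y)$ is constant on $L_y$. The last holds because, by \eqref{eq:chord},
$\mu$ is a quadratic divided by a linear polynomial in an affine parameter of
$L_y$, with $r$th powers as coefficients. By Theorem~\ref{thm:planar}(i),
\eqref{eq:jets} holds on $\Sigma$.

Fix a vertex $P_{yz}$ where both cubics are defined and $\ell_P$ is regular,
and where \eqref{eq:chord} holds on both lines. Choose coordinates in which the
conic at this vertex is $\{(1,u^2,u)\}$. On the two cubics, the coordinate
$\theta$ above $(1,u^2,u)$ is given by functions $\psi(u)$ and $\psi^*(u)$,
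respectively. With a general choice of the parameter,
\begin{equation}\label{eq:psi}
 \psi(u)=(\text{a quadratic polynomial})+\frac{\gamma}{u-u_0},\qquad\gamma\ne0,
\end{equation}
where $u_0$ and the parameters $u_y,u_z$ of $y,z$ are finite and distinct. The
function $\psi^*$ has the same shape.

Introduce local coordinates $(u_1,u_2)$ near $(u_y,u_z)$ by
$P=(-u_1u_2,-1,u_1+u_2)$, and let $\mathfrak m$ be the maximal ideal. The
coefficients of $Q^{[r]}$ are constant modulo $\mathfrak m^r$. So, modulo
$\mathfrak m^r$, the two sheets of $\Sigma$ are $u=u_1$ and $u=u_2$. On the
first sheet $\partial^{(j)}$ differentiates in $u_2$, and on the second it
differentiates in $u_1$.

By \eqref{eq:jets}, $\lambda+u_2\mu$ depends only on $u_2$ modulo
$\mathfrak m^9$. On $L_y$, which is the line $u_1=u_y$, it agrees with
$\psi(u_2)$ to order $r$. Arguing symmetrically, we obtain
\[
 \lambda+u_2\mu\equiv\psi(u_2),\qquad
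 \lambda+u_1\mu\equiv\psi^*(u_1)\pmod{\mathfrak m^9}.
\]
Up to a term linear in $u_2$, it follows that
\[
 \mu\equiv\frac{\gamma}{(u_0-u_1)(u_2-u_0)}
 +\frac{\psi(u_1)-\psi^*(u_1)}{u_2-u_1}\pmod{\mathfrak m^9}.
\]
For a function $e=\alpha/(u_2-u_0)+\beta/(u_2-u_1)$ of $u_2$, one has
\[
 \partial^{(2)}e\cdot\partial^{(4)}e-(\partial^{(3)}e)^2
 =\frac{\alpha\beta(u_1-u_0)^2}{(u_2-u_0)^5(u_2-u_1)^5}.
\]
So the last equation of \eqref{eq:jets} makes $\psi-\psi^*$ vanish to order
five at $u_y$. Its numerator has degree at most four. Hence $\psi=\psi^*$,
proving the claim.

\smallskip\noindent\emph{Step 4: the degree bound.}
Let $\Gamma=\Gamma_{yz}$. Over a general line $P'\cdot v=0$ lies one chord of
$\Gamma$ that avoids $x$. It is the graph of a linear form $\ell^\Gamma_{P'}$.
In the coordinates of Step~3, the polynomial part of \eqref{eq:psi} contributes
a fixed linear form on $\F^3$. The polar part contributes
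\[
 \gamma\,\frac{v_2-(P'_2-u_0)v_0}{A_\Gamma\cdot P'},\qquad
 A_\Gamma=(1,u_0^2,u_0).
\]
So the value of $\ell^\Gamma_{P'}$ at a vector depending linearly on $P'$ is a
quadratic form divided by $A_\Gamma\cdot P'$. In the coordinates of Step~1, its
coefficient $\mu$ is therefore
\[
 \mu_\Gamma(P')=\frac{W_\Gamma(P')}{A_\Gamma\cdot P'},\qquad
 \deg W_\Gamma\leqslant2.
\]
By \eqref{eq:chord} this has a pole on $L_y$, so the fraction is in lowest
terms. The point $A_\Gamma$ is the value of the right side of \eqref{eq:A} at
the vertex. Normalize its first coordinate to be one.

The coefficients of $A_\Gamma$ and $W_\Gamma$ are rational functions of bounded
degree in those of $f_x,h_x,f_y,h_y$. Along $L_y$ they are thus $r$th powers of
functions of degree $O(m)$. By Step~3 these functions agree at almost all
vertices. Lemma~\ref{lem:glue} now gives a vector $A(P)$ of forms of degree
$m_A=O(m)$ that have no common factor and satisfy \eqref{eq:A}. It also gives a
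quadratic polynomial $W(P;P')$ in $P'$, not divisible by $A(P)\cdot P'$, whose
coefficients are rational functions of $P$ of degree $O(m)$. They satisfy
\[
 \mu(P)=\frac{W^{[r]}(P;P)}{A^{[r]}(P)\cdot P},
\]
where $W^{[r]}$ has the $r$th powers of these coefficients. Indeed, this
equation has degree $o(q)$ and holds at almost all vertices.

The denominator has gradient $A^{[r]}$, so it is squarefree. Consider one of
its components along which $\mu$ has no pole. Discard the line at infinity and
the poles of the coefficients of $W$, which have total degree $O(m)$. Then
$W^{[r]}(P;P)=0$ on the component. One affine coordinate is a separating
variable there, and $A^{[r]}\cdot P=0$ expresses the other linearly in it over
the $r$th powers. Substitution gives an equation of degree at most two for a
separating variable over the $r$th powers, and such an equation is trivial.

So $A(P)\cdot P'$ divides $W(P;P')$ at a general point $P$ of the component.
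This is a nontrivial condition of degree $O(m)$ on $P$. All the remaining
components divide $\tau$. Therefore
$rm_A\leqslant D+O(m)=(1+o(1))q/r$.
\end{proof}

\section{Deduction of the main theorem}\label{sec:deduction}

Let $X$ be an arc in $\F_q^7$ that lies on no normal rational curve. We derive
a contradiction when $t/q$ is small.

By Lemma~\ref{lem:projection}, applied repeatedly, almost all projections from
three or four points lie on no normal rational curve. Call a set
$S=\{x_1,\ldots,x_5\}\subseteq X$ \emph{good} if the following hold.
Theorem~\ref{thm:planar} applies to each $x_i$ in $X/(S\setminus\{x_i\})$, with
one common $r$. The conclusion of Theorem~\ref{thm:space} holds for each
ordered pair $(x_j,x_i)$ in $X/(S\setminus\{x_i,x_j\})$. Almost all $S$ are
good.

For each good $S$, fix adapted coordinates and write $f_i,h_i,\rho_i,\sigma_i$
for the data of $x_i$. The $\rho_i$ are distinct. Let $\CR(p_1,p_2,p_3;p_4)$ be
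the image of $p_4$ under the projectivity that sends $p_1,p_2,p_3$ to
$0,\infty,1$.

\begin{lemma}\label{lem:pencil}
Every good $S$ can be numbered so that
\[
 \CR(\rho_1,\rho_2,\rho_3;a)=\CR(\sigma_1,\sigma_2,\sigma_3;\vartheta).
\]
For all but $O(q/r^2)$ values $a\in\F_q$, the common value lies in
$\F_r\cup\{\infty\}$.
\end{lemma}

\begin{proof}
Using Theorem~\ref{thm:planar}(iii), replace $\vartheta$ by an indeterminate
$z$. We obtain $f_i(u,z)$ and $h_i(u,z)$ with small coefficients. View them as
forms of bidegrees $(1,1)$ and $(2,1)$ on $\mathbb P^1\times\mathbb P^1$ over
$\F(a)$. Since $\rho_i$ is not small, the curve $f_i=0$ is the graph of a
projectivity $u=\rho_i(z)$. These five curves are distinct, and $f_i$ does not
divide $h_i$.

Fix $i$. For $j\ne i$, put $R(z)=(h_i/f_i)(\rho_j(z),z)$. By
Theorem~\ref{thm:space}, the function $R(\vartheta)+e\rho_j(\vartheta)$ has
degree at most $(1+o(1))q/r$ for every $e\in\F$. By Lemma~\ref{lem:degree},
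$R+e\rho_j$ has degree at most one in $z$. So $R$ has at most a simple pole,
located at the pole of $\rho_j$. Thus $R=\alpha+\beta\rho_j$ with
$\alpha,\beta\in\F(a)$, and
\[
 h_i=(\alpha+\beta u)f_i+l_jf_j
\]
for a nonzero form $l_j$ of bidegree $(1,0)$.

The form $h_i$ has at most three zeros on the curve $f_i=0$, and the zero of
$l_j$ is one of them. There are four choices of $j$, so two of the $l_j$ are
proportional. The corresponding $f_j$ are then proportional modulo $f_i$. After
renumbering,
\[
 \lambda_1f_1+\lambda_2f_2+\lambda_3f_3=0,\qquad\lambda_l\in\F(a)^\times.
\]

Put $\chi(u,z)=-\lambda_1f_1/(\lambda_2f_2)$. The projectivity
$u\mapsto\chi(u,\vartheta)$ sends $\rho_1,\rho_2,\rho_3$ to $0,\infty,1$. By
Theorem~\ref{thm:planar}(iii) and Lemma~\ref{lem:degree},
$f_l(a,z)=\kappa_l(z-\sigma_l)$. So the projectivity $z\mapsto\chi(a,z)$ sends
$\sigma_1,\sigma_2,\sigma_3$ to $0,\infty,1$. Both cross-ratios therefore equal
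$\chi(a,\vartheta)$.

Take $a\in\F_q$ at which $\sigma_1,\sigma_2,\sigma_3$ are finite and distinct.
The first cross-ratio is then the $r$th power of the second. So the common
value is fixed by the $r$th power map.
\end{proof}

The pigeonhole step above is the only place where $k\geqslant7$ is needed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $k=7$, and let $X$ be as above. The conclusion of
Lemma~\ref{lem:pencil} depends only on the set $\{x_1,x_2,x_3\}$. So it holds
for a proportion at least $\frac1{10}-o(1)$ of the ordered five-tuples. Choose
$T=\{x_1,\ldots,x_4\}$ and a set $Y$ with $|Y|\geqslant q/20$ such that
$(x_1,\ldots,x_4,y)$ is good and satisfies this conclusion for every $y\in Y$.

Work in the dual plane of $X/T$, with its $r,m,Q$. For $j=1,2,3$, let $A_j$ be
the vector that Theorem~\ref{thm:space} attaches to $x_j$ in
$X/(T\setminus\{x_j\})$. By \eqref{eq:A}, $Q(P,A_j(P))$ vanishes on $L_y$ for
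every $y\in Y$, and hence identically. No two of the $A_j$ are proportional. So
there is a curve $\mathcal K$ of degree $O(m)$ outside which $Q(P,v)=0$ is a
nonsingular conic and $A_1(P),A_2(P),A_3(P)$ are three distinct points on it.

For almost all $z\in X/T$, the line $L_z$ is not contained in $\mathcal K$, and
$z^{[1/r]}$ lies on this conic for all $P\in L_z$. Taking the cross-ratio on
the conic, define
\[
 \chi_z(P)=\CR\bigl(A_1(P),A_2(P),A_3(P);z^{[1/r]}\bigr),
 \qquad P\in L_z\setminus\mathcal K.
\]
This is a map to $\mathbb P^1$ of degree $O(m)$.

For $y\in Y$, compute $\chi_z(P_{yz})$ by projecting the conic from
$y^{[1/r]}$. For almost all $z$, equation \eqref{eq:A} shows that the result is
$\CR(\sigma_1,\sigma_2,\sigma_3;\vartheta)$ at $a=a_z$. By
Lemma~\ref{lem:pencil}, it lies in $\F_r\cup\{\infty\}$. So, for almost all
$z$, the map $\chi_z$ takes values in this set at no fewer than $q/40$ points.
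A nonconstant map of degree $O(m)$ does so at only $O(mr)=o(q)$ points. Hence,
for almost all $z$, the map $\chi_z$ is a constant in $\F_r\cup\{\infty\}$.

Suppose $z\ne z'$ have the same constant. Then $P_{zz'}\in\mathcal K$, because
distinct points of a nonsingular conic have distinct cross-ratios with three
given points. But $L_z$ meets $\mathcal K$ in $O(m)$ points. So each of the
$r+1$ constants occurs $O(m)$ times, and
\[
 (1-o(1))q\leqslant(r+1)\,O(m)=o(q).
\]
This is a contradiction. Thus there is an absolute constant
$c\in(0,\frac1{10})$ such that the theorem holds for $k=7$.

For $k>7$, every projection $X/x$ has the same $t\leqslant cq$. Induction and
Lemma~\ref{lem:projection} complete the proof.
\end{proof}

\section{Applications to complete arcs and MDS codes}\label{sec:applications}

An arc is \emph{complete} if it is contained in no larger arc. The lower bound
in Corollary~\ref{cor:complete} comes from the classical construction of arcs
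on elliptic curves, which we recall.

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
Put $k=N+1$. A complete arc contained in a normal rational curve is the whole
curve. So Theorem~\ref{thm:main} gives the upper bound.

The curve $y^2=x^3-x$ and its quadratic twist both have even order, and their
orders sum to $2q+2$. Choose one of order at least $q+1$, and let $B$ be a
subgroup of index two in its group of rational points. Embed the curve in
$\mathrm{PG}(N,q)$ by a rational divisor of degree $k$ whose sum is not in $B$.
No $k$ points of $B$ lie in a hyperplane, so $B$ is an arc of size at least
$(q+1)/2>2k$.

The embedded curve is projectively normal, so $B$ imposes $2k$ conditions on
quadrics. A subset of a normal rational curve imposes at most $2k-1$. Hence no
complete arc containing $B$ is a normal rational curve.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Duality preserves MDS codes and generalized Reed--Solomon codes, so we may
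assume $k\leqslant n-k$. Then $k\geqslant7$ and $n\geqslant(1-c)q+k-1$. Apply
Theorem~\ref{thm:main} to the columns of a generator matrix.
\end{proof}

\end{document}
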